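\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\RR}{\mathbb R}
\newcommand{\NN}{\mathbb N}
\newcommand{\BB}{\mathbb B}
\newcommand{\EE}{\mathbb E}
\newcommand{\Sp}{\mathbb S}
\newcommand{\mX}{\mathcal X}
\newcommand{\mU}{\mathcal U}
\newcommand{\mA}{\mathcal A}
\newcommand{\mB}{\mathcal B}
\newcommand{\mF}{\mathcal F}
\newcommand{\mG}{\mathcal G}
\newcommand{\mM}{\mathcal M}
\newcommand{\mT}{\mathcal T}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\rd}{\,\mathrm d}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}

\title{On homogeneous statistical solutions of the Boltzmann equation}
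\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Boltzmann equation is studied for a gas that fills the whole space, is not periodic, and has no prescribed behavior at infinity. Large data of this kind were known to have solutions only for a short time. We prove that, for every translation-invariant law with finite mean densities of mass, energy and entropy, almost every initial datum has a global renormalized solution. No smallness, regularity or mixing is assumed. The solutions are distributed according to a translation-invariant measure on trajectories which satisfies the $H$-theorem in the mean. The result covers the DiPerna--Lions class of cutoff kernels and, with a defect measure, long-range interactions. As applications, we obtain global solutions for quasi-periodic data with arbitrary frequencies and almost every phase, the relaxation of the infinite gas to mixtures of global Maxwellians, and a weak--strong uniqueness principle.
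\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The global theory of the Boltzmann equation
\begin{equation}\label{eq:B}
\partial_t f+v\cdot\nabla_x f=Q(f),\qquad f|_{t=0}=f_0,\qquad x,v\in\RR^d,
\end{equation}
for large data began with the renormalized solutions of DiPerna and Lions \cite{DL89,DL91}, and was extended to long-range interactions by Alexandre and Villani \cite{AV}. It applies to a gas of finite total mass, energy and entropy, and equally to a periodic gas \cite{BGL}. Lions \cite{LionsInf} treated a gas of infinite mass which approaches Maxwellians, or a given reference solution, at infinity. Other solutions of infinite mass or energy have been built near vacuum or near special solutions \cite{MP,Arsenio}. In each case the behavior of the gas at large distances is fixed in advance.

Alexandre, Morimoto, Ukai, Xu and Yang \cite{AMUXY} drew attention to this restriction. They solved \eqref{eq:B} locally in time in uniformly local Sobolev spaces, which contain almost periodic data, and left global existence open; see also \cite{HST} for the local theory. Global existence in those spaces would include the regularity problem for large periodic data. To our knowledge, however, the question has remained open for weak solutions as well, already for a large, smooth, quasi-periodic datum.

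The difficulty is that the conservation laws do not localize. The flux of energy is a third moment of $f$, which is not controlled, and particles can reach a given ball from arbitrarily far away. In fact, uniformly local bounds on the initial mass, energy and entropy give no local bound on the energy at later times (Remark \ref{rmk:focus}).

In this work we solve the existence problem, in the class of renormalized solutions, for all statistically homogeneous data. Let $\mu$ be a probability measure on initial data which is invariant under space translations and has finite mean densities of mass, energy and entropy. Our main result, Theorem \ref{thm:main}, provides a translation-invariant measure on trajectories with initial law $\mu$ which is carried by global renormalized solutions. It conserves the mean mass and momentum and satisfies the mean energy and entropy inequalities. The kernel may be any cutoff kernel of the DiPerna--Lions class, such as that of hard spheres. It may also be a non-cutoff kernel, in a range that includes all three-dimensional inverse power laws decaying faster than the Coulomb one. In the latter case the equation holds with a defect measure, as in \cite{AV}.

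The measure is obtained as a limit of randomly shifted periodic solutions of growing period. For these, the global conservation laws become local bounds in expectation. The bounds available for a single trajectory are weaker than the usual ones, being local in space and only integrable in time. Theorem \ref{thm:compact} shows that they still give strong compactness and allow passing to the limit in the equation. For this we regard the collision terms as uniformly continuous functions on compact sets of velocity distributions, and use only convergence in measure in $(t,x)$.

We give three applications. The first is global existence for almost every phase of a quasi-periodic datum, with no arithmetic condition, and for almost every element of the hull of an almost periodic datum (Corollary \ref{cor:qp}). The second concerns large times: on every bounded window, the gas approaches the set of Maxwellians with constant parameters, strongly and in the mean (Theorem \ref{thm:relax}). For a periodic or confined gas, results of this type go back to \cite{Desv,LionsFIO}. The third shows, for cutoff kernels, that our solutions continue the local bounded solution when there is one (Theorem \ref{thm:ws}).

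The scope of these results should be stated plainly. Existence is obtained for almost every datum, and the case of an arbitrary individual bounded datum remains open. The limiting Maxwellian may be random and may depend on the sequence of times. No uniqueness is claimed beyond Theorem \ref{thm:ws}; non-uniqueness of periodic renormalized solutions has been announced in \cite{OAI}. We also do not address the removal of the defect measure, which is studied for hard potentials and finite mass in \cite{LN}.

Several of our tools come from earlier work. Homogeneous statistical solutions and their periodic approximation were introduced by Vishik and Fursikov for the Navier--Stokes equations \cite{VF}, and stationary random data for Schr\"odinger equations are treated in \cite{Due}. Probabilistic compactness was applied to a stochastically forced Boltzmann equation of finite mass in \cite{PSS}. To locate the carrier of a limit measure we use the argument of Bronzi, Mondaini and Rosa \cite[Theorem 3.1]{BMR}. On the kinetic side we rely on velocity averaging \cite{GLPS,Gerard}, on Lions's smoothing theorem for the gain term and his use of it to obtain strong compactness \cite{LionsFIO,Lions98}, and on the decomposition of the non-cutoff operator in \cite{ADVW,AV}.

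The paper is organized as follows. Section \ref{sec:prelim} fixes the setting and states the results that we quote. Section \ref{sec:ind} contains the compactness theorem for individual solutions, and Section \ref{sec:stat} the construction of statistical solutions. The applications are in Section \ref{sec:app}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Functional setting}

Throughout, $d\ge2$, $\jb v^2=1+|v|^2$, and $\mT=\partial_t+v\cdot\nabla_x$. We write $\BB_R$ for the ball of radius $R$ centered at the origin of $\RR^d$, and $Z_k=(0,k)\times\BB_k$. For a function $g=g(v)\ge0$, set
\[
N(g)=\int g\,(\jb v^2+\log^+g)\rd v,\qquad H(g)=\int g\log g\rd v .
\]
Since $-g\log g\le ag+e^{-a}$ for $a\ge0$, we have
\begin{equation}\label{eq:NH}
N(g)\le\int(1+2|v|^2)g\rd v+H(g)+\pi^{d/2}.
\end{equation}

The following consequence of the Dunford--Pettis and Vitali theorems is used repeatedly.
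\begin{itemize}
\item[(V)] Let $S$ be a finite measure space and let $f_j\ge0$ on $S\times\RR^d$ satisfy $\sup_j\int_SN(f_j)<\infty$. Then $\{f_j\}$ is weakly relatively compact in $L^1(S\times\RR^d)$, and $\{\int f_j\rd v\}$ is equi-integrable on $S$. If $f_j\to f$ in measure on each $S\times\BB_R$, then $\jb v^af_j\to\jb v^af$ in $L^1(S\times\RR^d)$ for all $a<2$.
\end{itemize}
Fix $\{\psi_i\}\subset C_c^\infty(\RR^d)$ dense in the unit ball of $C_0(\RR^d)$, and define on $L^1(\RR^d)$ the distance
\[
\delta(g,h)=\sum_{i\ge1}2^{-i}\Big|\int(g-h)\psi_i\rd v\Big| .
\]
Each set $\{g\ge0:N(g)\le\Lambda\}$ is weakly compact in $L^1$, and $\delta$ metrizes its weak topology.

Let $X$ and $Y$ be the cones of nonnegative functions in $L^1_\loc(\RR^{2d})$ and $L^1_\loc([0,\infty)\times\RR^{2d})$, with the strong topologies. The trajectory space is the Polish space $\mX=X\times Y$ of pairs $(f_0,f)$. The translations $\tau_af=f(\cdot,\cdot+a,\cdot)$ in the variable $x$ act continuously on these spaces. A probability measure, or a random function, is called \textbf{homogeneous} if its law is invariant under all $\tau_a$. If $G\ge0$ is homogeneous, then $\EE G$ is a.e.\ independent of $x$. Hence, for every measurable $a(t,v)$,
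\begin{equation}\label{eq:shear}
\EE\int_{[0,1]^d}G(t,x+a(t,v),v)\rd x=\EE\int_{[0,1]^d}G(t,x,v)\rd x\quad\text{for a.e. }(t,v).
\end{equation}
For a functional $F$ of velocity distributions, we denote the \textbf{mean densities} by
\[
\overline F(t)=\EE\int_{[0,1]^d}F(f(t,x,\cdot))\rd x,\qquad \overline F_0=\EE\int_{[0,1]^d}F(f_0(x,\cdot))\rd x .
\]
We use this notation in particular for $m(g)=\int g\rd v$, $p(g)=\int vg\rd v$ and $e(g)=\int|v|^2g\rd v$.

\subsection{The collision operator}

For $z=v-v_*$ and $\sigma\in\Sp^{d-1}$, let
\[
v'=\frac{v+v_*}2+\frac{|z|}2\sigma,\qquad v_*'=\frac{v+v_*}2-\frac{|z|}2\sigma,\qquad \cos\theta=\frac{z\cdot\sigma}{|z|},
\]
and write $g_*=g(v_*)$, $g'=g(v')$, $g_*'=g(v_*')$. A kernel is a measurable function $B\ge0$ of $|z|$ and $\theta$. The involution $(v,v_*,\sigma)\mapsto(v',v_*',z/|z|)$ preserves $B$ and the Lebesgue measure. With $A(z)=\int B\rd\sigma$, set
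\[
Q^+(g)=\iint Bg'g_*'\rd\sigma\rd v_*,\qquad L(g)=A*g,\qquad Q(g)=Q^+(g)-gL(g),
\]
\[
E(g)=\iint B\,(g'g_*'-gg_*)\log\frac{g'g_*'}{gg_*}\rd\sigma\rd v_*,\qquad D(g)=\frac14\int E(g)\rd v .
\]
Here $(a-b)\log(a/b)$ is extended to a convex, lower semicontinuous function from $[0,\infty)^2$ to $[0,\infty]$. We assume one of the following two hypotheses.
\begin{itemize}
\item[(C)] $A\in L^1_\loc(\RR^d)$, and $\int_{\BB_R}A(v-w)\rd v=o(|w|^2)$ as $|w|\to\infty$, for each $R$.
\item[(NC)] $B=|z|^\gamma b(\cos\theta)$, where $\omega(\theta)=|\Sp^{d-2}|\,b(\cos\theta)\sin^{d-2}\theta$ vanishes for $\theta>\pi/2$ and lies between two positive multiples of $\theta^{-1-2s}$ on $(0,\pi/2]$. The exponents satisfy $0<s<1$, $\gamma>-d$ and $\gamma+2s<2$.
\end{itemize}
Three-dimensional inverse power laws correspond to (NC) with $\gamma=1-4s$. For the behavior at large times we also need the following condition, which is automatic under (NC).
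\begin{itemize}
\item[(P)] $B>0$ almost everywhere on $\{\theta\le\pi/2\}$.
\end{itemize}
For $n\in\NN$, let $B_n=B$ under (C), and $B_n=B\mathbf 1_{\{\theta\ge1/n\}}$ under (NC). These kernels satisfy (C). We put $B_\infty=B$ and write $Q_n^+,L_n,Q_n,D_n$ for the objects associated with $B_n$.

Let $\mM$ be the set of Maxwellians $a\,e^{-c|v-u|^2}$, with $a\ge0$, $c>0$, $u\in\RR^d$. We quote two facts.
\begin{itemize}
\item[(K1)] If $N(g)<\infty$ and $g'g_*'=gg_*$ a.e., then $g\in\mM$; see \cite{LionsFIO,Vil}. By the symmetry $\sigma\mapsto-\sigma$, this applies when (P) holds and $D(g)=0$.
\item[(K2)] If the kernel is $\Phi(|z|)b(\cos\theta)$ with $\Phi\in C_c^\infty(0,\infty)$ and $b\in C_c^\infty(-1,1)$, then $\|Q^+(g)\|_{H^{(d-1)/2}}\le C\|g\|_{L^1}\|g\|_{L^2}$; see \cite{LionsFIO,MV}.
\end{itemize}
Two elementary inequalities hold for every cutoff kernel. Separating the cases $g'g_*'\le Kgg_*$ and $g'g_*'>Kgg_*$, as in \cite{DL89}, gives
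\begin{equation}\label{eq:ark}
Q^+(g)\le KgL(g)+\frac{E(g)}{\log K},\qquad K>1.
\end{equation}
The triangle inequality in $L^2(B\rd\sigma\rd v_*)$ and the bound $4(\sqrt a-\sqrt b)^2\le(a-b)\log(a/b)$ give
\begin{equation}\label{eq:sqrt}
\int\Big(\sqrt{Q^+(g)}-\sqrt{gL(g)}\Big)^2\rd v\le D(g).
\end{equation}

\subsection{Renormalized solutions}

Let $\mB$ be the set of bounded, nondecreasing, concave functions $\beta\in C^1([0,\infty))$ with $\beta(0)=0$. They satisfy $a\beta'(a)\le\beta(a)$, and so $\beta'(a)\le C/(1+a)$.

Under (NC), the product $\beta'(g)Q(g)$ is defined as in \cite{AV}. Denote by $[\,\cdot\,]_\theta$ the average over the vectors $\sigma$ that make the angle $\theta$ with $z$. For $n\in\NN\cup\{\infty\}$ and $0\le\varphi\in C_c^\infty(\RR^d)$, set
\[
\kappa_n=\int_{1/n}^{\pi/2}\big(\cos^{-d-\gamma}\tfrac\theta2-1\big)\omega\rd\theta,\qquad
\Theta_n\varphi(v,v_*)=|z|^\gamma\int_{1/n}^{\pi/2}[\varphi(v')-\varphi(v)]_\theta\,\omega\rd\theta,
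\]
and $\Gamma(a,b)=\beta(a)+\beta'(a)(b-a)-\beta(b)\ge0$. Note that $\kappa_n\uparrow\kappa_\infty<\infty$. Define
\begin{align*}
I_n(g,\varphi)&=\kappa_n\int\big(g\beta'(g)-\beta(g)\big)(|\cdot|^\gamma*g)\,\varphi\rd v+\iint g_*\,\beta(g)\,\Theta_n\varphi\rd v\rd v_*,\\
J_n(g,\varphi)&=\iiint B_n\,g_*'\,\Gamma(g,g')\,\varphi\rd\sigma\rd v_*\rd v\ \ge0 .
\end{align*}
We include a proof of the estimates that we need, which are variants of those in \cite{ADVW,AV}.

\begin{lemma}\label{lem:nc}
Assume (NC), and fix $a\in(2s,2]$ with $\gamma+a<2$. Then, for $n\in\NN\cup\{\infty\}$,
\begin{equation}\label{eq:Theta}
\int|\Theta_n\varphi|\rd v\le C\jb{v_*}^{\gamma+a},\qquad \int|\Theta_\infty\varphi-\Theta_n\varphi|\rd v\le Cn^{2s-a}\jb{v_*}^{\gamma+a},
\end{equation}
and $|I_n(g,\varphi)|\le CN(g)$. The constants are independent of $n$, and depend on $\varphi$ only through its $C^2$ norm and its support. If $n<\infty$ and $N(g)+D_n(g)<\infty$, then
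\begin{equation}\label{eq:split}
\int\beta'(g)Q_n(g)\varphi\rd v=I_n(g,\varphi)+J_n(g,\varphi).
\end{equation}
\end{lemma}

\begin{proof}
We have $v'-v_*=|z|\cos(\theta/2)\,\nu$ with $|\nu|=1$. By rotation invariance, $\nu$ is uniformly distributed on the sphere when $z/|z|$ is uniform and $\sigma$ is averaged at fixed $\theta$. Polar coordinates centered at $v_*$ thus give, for $h\ge0$,
\begin{equation}\label{eq:cancel}
\int|z|^\gamma[h(v')]_\theta\rd v=\cos^{-d-\gamma}\tfrac\theta2\int|z|^\gamma h(v)\rd v .
\end{equation}
The same formula holds with $(v,v')$ replaced by $(v_*,v_*')$.

Let $\varphi$ be supported in $\BB_R$, and put $G(\theta)=\int|z|^\gamma\,|[\varphi(v')-\varphi(v)]_\theta|\rd v$. Since $\int_{\BB_R}|z|^\gamma\rd v\le C\jb{v_*}^\gamma$, formula \eqref{eq:cancel} gives $G(\theta)\le C\jb{v_*}^\gamma$. Suppose next that $\theta\jb{v_*}\le1$. The integrand vanishes unless $|z|\le\sqrt2(|v_*|+R)$. In that case $|v'-v|=|z|\sin(\theta/2)\le C$, so only $v$ in a fixed ball contributes. As $[v'-v]_\theta=-z\sin^2(\theta/2)$, Taylor's formula yields $G(\theta)\le C\theta^2\jb{v_*}^{\gamma+2}$. In all cases, therefore, $G(\theta)\le C\theta^a\jb{v_*}^{\gamma+a}$. Integration against $\omega$ proves \eqref{eq:Theta}, and the bound on $I_n$ follows.

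Finally, integrate against $B_n\varphi$ the identity
\[
\beta'(g)(g'g_*'-gg_*)=\big(g\beta'(g)-\beta(g)\big)(g_*'-g_*)+\big(g_*'\beta(g')-g_*\beta(g)\big)+g_*'\Gamma(g,g').
\]
The first two terms on the right are absolutely integrable, by \eqref{eq:cancel}. Applying \eqref{eq:cancel} to the first and the involution to the second gives \eqref{eq:split}.
\end{proof}

\begin{definition}\label{def:sol}
Let $f_0\in X$ with $N(f_0)\in L^1_\loc(\RR^d)$. A function $f\in Y$ is a \textbf{global renormalized solution} of \eqref{eq:B} with datum $f_0$ if
\begin{enumerate}[label=(\roman*)]
\item $N(f)+D(f)\in L^1(Z_k)$ for every $k$;
\item $\iiint f\,\mT\chi+\iint f_0\,\chi(0)=0$ for every $\chi=\chi(t,x)\in C_c^\infty([0,\infty)\times\RR^d)$;
\item for every $\beta\in\mB$ and $0\le\varphi\in C_c^\infty([0,\infty)\times\RR^{2d})$,
\[
-\iiint\beta(f)\mT\varphi-\iint\beta(f_0)\varphi(0)\quad
\begin{cases}
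=\iiint\beta'(f)Q(f)\varphi&\text{under (C)},\\[1mm]
\ge\iint(I_\infty+J_\infty)(f,\varphi)\rd x\rd t&\text{under (NC)}.
\end{cases}
\]
\end{enumerate}
We denote by $\mU\subset\mX$ the set of such pairs $(f_0,f)$.
\end{definition}

Under (C), condition (i) and \eqref{eq:ark} imply that $L(f)$ and $Q^+(f)/(1+f)$ are locally integrable, and this is the notion of \cite{DL89}. Under (NC) it is the notion of solution with defect measure of \cite{AV}, with conservation of total mass replaced by the local law (ii). We use the following existence theorem; see \cite{DL89,DL91}, and \cite{BGL} for the periodic setting.

\begin{theorem}[DiPerna--Lions]\label{thm:DL}
Assume (C). Let $f_0\in X$ be periodic with respect to a cube $\Pi$, with $\int_\Pi N(f_0)<\infty$. Then there is a $\Pi$-periodic global renormalized solution $f$. For all $t$, it conserves $\int_\Pi m(f)$ and $\int_\Pi p(f)$, and
\[
\int_\Pi e(f(t))\le\int_\Pi e(f_0),\qquad \int_\Pi H(f(t))+\int_0^t\!\!\int_\Pi D(f)\le\int_\Pi H(f_0).
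\]
\end{theorem}

\begin{remark}\label{rmk:focus}
These bounds have no uniformly local counterpart. For $R\ge1$, the function
\[
f^R(t,x,v)=R^{-2}\exp\big(-|x+(1-t)v|^2-R^{-2}|v|^2\big)
\]
is Maxwellian in $v$ and satisfies $\mT f^R=0$, so it solves \eqref{eq:B} for every kernel. The quantity $\sup_xN(f^R(0,x,\cdot))$ is bounded independently of $R$. However, $f^R\ge e^{-5}R^{-2}$ when $|x|\le1$, $|v|\le R$ and $|t-1|\le1/R$. Thus $\int_{Z_2}e(f^R)\ge cR^{d-1}$.
\end{remark}

\subsection{Carriers of limit measures}

The next lemma is a sequential form of \cite[Theorem 3.1]{BMR}. The proof is short in a Polish space.

\begin{lemma}\label{lem:carrier}
Let $\rho_n$ be Borel probability measures on a Polish space, and let $\mathcal V$ be a subset of that space. Suppose that for each $\varepsilon>0$ there are Borel sets $\mA_n$ such that
\begin{enumerate}[label=(\roman*)]
\item $\rho_n(\mA_n)\ge1-\varepsilon$ for all $n$;
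\item every sequence $w_j\in\mA_{n_j}$ with $n_j\to\infty$ has a subsequence converging to a point of $\mathcal V$.
\end{enumerate}
Then $\{\rho_n\}$ is tight, and each of its weak limit points is carried by a $\sigma$-compact subset of $\mathcal V$.
\end{lemma}

\begin{proof}
By inner regularity we may take $\mA_n$ compact, with $\rho_n(\mA_n)\ge1-2\varepsilon$. By (ii), the decreasing sets $\mF_l=\overline{\bigcup_{n\ge l}\mA_n}$ are compact and their intersection lies in $\mathcal V$. This gives tightness. A limit point $\rho$ satisfies $\rho(\mF_l)\ge1-2\varepsilon$ for all $l$, by the portmanteau theorem, and hence $\rho(\bigcap_l\mF_l)\ge1-2\varepsilon$. Now let $\varepsilon\to0$ along a sequence.
\end{proof}

\section{Convergence of individual solutions}\label{sec:ind}

This section is deterministic. We first prove a version of the averaging lemma \cite{GLPS,Gerard} that serves for both classes of kernels.

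\begin{lemma}\label{lem:avg}
Let $\{h_j\}$ be bounded in $L^\infty((0,\infty)\times\RR^{2d})$. Suppose that, for each $\varphi\in C_c^\infty(\RR^d)$, the distributions $\int(\mT h_j)\varphi\rd v$ form a locally bounded sequence of measures on $(0,\infty)\times\RR^d$. Then $\{\int h_j\psi\rd v\}$ is relatively compact in $L^1(Z_k)$, for all $\psi\in C_c^\infty(\RR^d)$ and all $k$.
\end{lemma}

\begin{proof}
After multiplication by a cutoff function, we may assume that all $h_j$ vanish for $(t,x)$ outside a fixed compact subset of $(0,\infty)\times\RR^d$. The distributions $\nu_{j,\varphi}=\int(\mT h_j)\varphi\rd v$ are bounded as measures, so they are relatively compact in $W^{-1,q}$ for $1<q<(d+1)/d$. They are also bounded in $W^{-1,r}$ for every finite $r>1$. By interpolation they are relatively compact in $H^{-1}(\RR^{1+d})$.

Let $\psi$ be supported in $\BB_R$, and let $\varepsilon>0$. For each unit vector $(\tau,\xi)$ the set $\{v:\tau+v\cdot\xi=0\}$ is null, so there is $\varphi\in C_c^\infty(\BB_R)$ with $\|\psi-(\tau+v\cdot\xi)\varphi\|_{L^2}<\varepsilon$. By compactness of the sphere, finitely many functions $\varphi_1,\dots,\varphi_l$ serve for all unit vectors. Taking the Fourier transform in $(t,x)$, we get
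\[
\Big|\int\widehat h_j(\zeta,v)\psi\rd v\Big|\le\varepsilon\|\widehat h_j(\zeta,\cdot)\|_{L^2(\BB_R)}+\sum_{i=1}^l\frac{|\widehat\nu_{j,\varphi_i}(\zeta)|}{|\zeta|}.
\]
The $L^2$ norm of the last sum on $\{|\zeta|>K\}$ tends to zero as $K\to\infty$, uniformly in $j$. Since $\varepsilon$ is arbitrary, the averages are relatively compact in $L^2$.
\end{proof}

We next consider the collision terms at a single point $(t,x)$. Let $L^0(\BB_R)$ be the metric space of measurable functions on $\BB_R$, with convergence in measure.

\begin{lemma}\label{lem:point}
Assume (C). The set $\mG_\Lambda=\{g\ge0:N(g)+D(g)\le\Lambda\}$ is compact for $\delta$, and the maps $L$ and $Q^+$ are uniformly continuous from $(\mG_\Lambda,\delta)$ to $L^0(\BB_R)$.
\end{lemma}

\begin{proof}
Let $g_j\in\mG_\Lambda$ converge weakly in $L^1$ to $g$. Then $g_j\otimes g_j\rightharpoonup g\otimes g$ in $L^1(\RR^{2d})$. As a function of the tensor product, $D$ is convex and, by Fatou's lemma, strongly lower semicontinuous. It is therefore weakly lower semicontinuous, and so is $N$. Hence $g\in\mG_\Lambda$, and $\mG_\Lambda$ is compact. It remains to prove continuity.

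We first truncate the kernel. Let $B^r=\min(B,r)\mathbf 1_{\{|z|\le r\}}$, with associated $A^r$, $L^r$ and $Q^{+,r}$. Then
\[
\varepsilon_r:=\sup_w\,\jb w^{-2}\int_{\BB_R}(A-A^r)(v-w)\rd v\longrightarrow0\quad\text{as }r\to\infty,
\]
by (C) for large $w$ and by dominated convergence for bounded $w$. Moreover,
\begin{equation}\label{eq:Ltail}
\|L(g)-L^r(g)\|_{L^1(\BB_R)}\le\varepsilon_rN(g),\qquad L^r(g)\le Cr\,m(g).
\end{equation}
Apply \eqref{eq:ark} to the kernel $B-B^r$, and discard the set $\{g>M\}$. For $g\in\mG_\Lambda$ and $\eta>0$ this gives
\[
\big|\{v\in\BB_R:Q^+(g)-Q^{+,r}(g)>2\eta\}\big|\le\frac{4\Lambda}{\eta\log K}+\frac\Lambda M+\frac{KM\Lambda\varepsilon_r}\eta .
\]
Choose $K$ and $M$ large, and then $r$ large. We see that $L^r\to L$ and $Q^{+,r}\to Q^+$ uniformly on $\mG_\Lambda$, as maps into $L^0(\BB_R)$. So it suffices to treat $B^r$.

Since $A^r$ is bounded, $L^r(g_j)\to L^r(g)$ pointwise. For $\psi\in L^\infty$ we have $\int Q^{+,r}(g_j)\psi=\iiint B^rg_jg_{j*}\psi(v')$, so $Q^{+,r}(g_j)\rightharpoonup Q^{+,r}(g)$ in $L^1$. We only have to show that this sequence is strongly relatively compact.

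Let $g_j^M=\min(g_j,M)\mathbf 1_{\BB_M}$. Then
\[
\|Q^{+,r}(g_j)-Q^{+,r}(g_j^M)\|_{L^1}\le Cr\Lambda\|g_j-g_j^M\|_{L^1},
\]
which tends to zero as $M\to\infty$, uniformly in $j$. For fixed $M$, approximate $B^r$ in $L^1(\RR^d\times\Sp^{d-1})$ by a finite linear combination $\widetilde B$ of kernels as in (K2). Replacing $B^r$ by $\widetilde B$ changes the gain term of $g_j^M$ by at most $M\Lambda\|B^r-\widetilde B\|_{L^1}$ in $L^1$. The new gain terms are supported in $\BB_{2M}$ and bounded in $H^{(d-1)/2}$, so they are relatively compact in $L^1$. Thus $\{Q^{+,r}(g_j)\}$ is totally bounded in $L^1$.
\end{proof}

\begin{lemma}\label{lem:glob}
Assume (C). Suppose that $f_j,f\ge0$ belong to $L^1(Z_k\times\RR^d)$, that $\int_{Z_k}(N+D)(f_j)\le C_0$, and that $\delta(f_j,f)\to0$ a.e.\ on $Z_k$. Then, on $Z_k\times\BB_R$,
\begin{enumerate}[label=(\roman*)]
\item $L(f_j)\to L(f)$ and $Q^+(f_j)\to Q^+(f)$ in measure;
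\item the sequences $L(f_j)$ and $Q^+(f_j)/(1+f_j)$ are bounded in $L^1$ and equi-integrable.
\end{enumerate}
Assertion (ii) requires only the bound on $f_j$.
\end{lemma}

\begin{proof}
Since each $\mG_\Lambda$ is compact, $(N+D)(f)\le\liminf_j(N+D)(f_j)$ a.e. Hence $\int_{Z_k}(N+D)(f)\le C_0$. For each $j$, both $f_j(t,x,\cdot)$ and $f(t,x,\cdot)$ lie in $\mG_\Lambda$ outside a set of points $(t,x)$ of measure at most $2C_0/\Lambda$. Assertion (i) follows from the uniform continuity in Lemma \ref{lem:point}, by letting $j\to\infty$ and then $\Lambda\to\infty$.

The claim on $L(f_j)$ in (ii) follows from \eqref{eq:Ltail} and (V). The other claim follows from it, because \eqref{eq:ark} gives $Q^+(f_j)/(1+f_j)\le KL(f_j)+E(f_j)/\log K$ for every $K>1$.
\end{proof}

We can now prove the compactness theorem.

\begin{theorem}\label{thm:compact}
Assume (C) or (NC). Let $n_j\in\NN\cup\{\infty\}$ tend to $\infty$, and let $f_j$ be a global renormalized solution for the kernel $B_{n_j}$, with datum $f_{0,j}$. Suppose that
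\begin{equation}\label{eq:local}
\sup_j\int_{Z_k}(N+D_{n_j})(f_j)<\infty\quad\text{for every }k.
\end{equation}
\begin{enumerate}[label=(\alph*)]
\item If $f_{0,j}\to f_0$ in $X$ and $N(f_{0,j})$ is bounded in $L^1_\loc(\RR^d)$, then a subsequence of $f_j$ converges in $Y$ to some $f$ with $(f_0,f)\in\mU$.
\item If (P) holds and $D_{n_j}(f_j)\to0$ in every $L^1(Z_k)$, then a subsequence of $f_j$ converges in $Y$ to some $f$ such that $\mT f=0$ for $t>0$ and $f(t,x,\cdot)\in\mM$ for a.e.\ $(t,x)$.
\end{enumerate}
In (b) no initial data are needed: it is enough that conditions (ii) and (iii) of Definition \ref{def:sol} hold for test functions vanishing near $t=0$.
\end{theorem}

\begin{proof}
We pass to subsequences without relabeling. By (V), $f_j\rightharpoonup f$ in every $L^1(Z_k\times\RR^d)$.

\emph{Step 1: velocity averages.} Let $\beta\in\mB$. We check that $h_j=\beta(f_j)$ satisfies the hypothesis of Lemma \ref{lem:avg}. Under (C), this follows from Lemma \ref{lem:glob}(ii). Under (NC), let $0\le\varphi\in C_c^\infty(\RR^d)$. By Definition \ref{def:sol} and \eqref{eq:split},
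\[
\int(\mT h_j)\varphi\rd v-I_{n_j}(f_j,\varphi)\ge0
\]
in distributions. The first term is bounded in distributions, and the second in $L^1(Z_k)$. These nonnegative measures are therefore locally bounded. This suffices, since every test function is a difference of two nonnegative ones.

Now take $\beta(a)=a/(1+\eta a)$. We have $0\le f_j-\beta(f_j)\le\eta Mf_j+f_j\mathbf 1_{\{f_j>M\}}$ for every $M$, so $\beta(f_j)\to f_j$ in $L^1(Z_k\times\RR^d)$ as $\eta\to0$, uniformly in $j$. It follows that $\int f_j\psi_i\rd v\to\int f\psi_i\rd v$ in $L^1(Z_k)$ for all $i$ and $k$. We may thus assume that $\delta(f_j,f)\to0$ a.e.

For fixed $l\in\NN$ we have $D_l\le D_{n_j}$ when $j$ is large. Lemma \ref{lem:glob}, applied to $B_l$, gives
\begin{equation}\label{eq:meas}
L_l(f_j)\to L_l(f),\qquad Q_l^+(f_j)\to Q_l^+(f)\qquad\text{in measure on each }Z_k\times\BB_R.
\end{equation}

In the next two steps we show that $f_j$ converges locally in measure. By (V), this implies
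\begin{equation}\label{eq:strong}
\jb v^af_j\to\jb v^af\quad\text{in }L^1(Z_k\times\RR^d),\quad\text{for all }k\text{ and all }a<2.
\end{equation}

\emph{Step 2: strong convergence in case (a), under (C).} Approximating $\log(1+a)$ by functions of $\mB$, we find that $w_j=\log(1+f_j)$ solves
\[
\mT w_j=Q^+(f_j)e^{-w_j}-L(f_j)(1-e^{-w_j}),\qquad w_j|_{t=0}=\log(1+f_{0,j}).
\]
The right-hand side is locally integrable, so $w_j$ is absolutely continuous along almost every line $t\mapsto(t,x+tv,v)$. For given coefficients $Q^+(f_j)$ and $L(f_j)$, the right-hand side is nonincreasing in $w_j$. Hence, along these lines,
\[
\mT|w_i-w_j|\le\frac{|Q^+(f_i)-Q^+(f_j)|}{1+\max(f_i,f_j)}+|L(f_i)-L(f_j)|=:r_{ij}.
\]
By Lemma \ref{lem:glob}, the functions $r_{ij}$ are equi-integrable on $Z_k\times\BB_R$ and tend to zero in measure as $i,j\to\infty$. So they tend to zero in $L^1$. For $t\le T$ and $k\ge\max(T,R+TR)$, integration along the lines gives
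\[
\iint_{\BB_R\times\BB_R}|w_i-w_j|(t,x+tv,v)\rd x\rd v\le\|f_{0,i}-f_{0,j}\|_{L^1(\BB_R\times\BB_R)}+\|r_{ij}\|_{L^1(Z_k\times\BB_R)}.
\]
Thus $\{w_j\}$ is a Cauchy sequence in $L^1_\loc$, and \eqref{eq:strong} follows.

\emph{Step 3: strong convergence under (NC), and in case (b).} Over the set of $(t,x)\in Z_k$ where $m(f)=0$, the nonnegative functions $f_j$ converge weakly to zero, hence strongly. Let $W=\{(t,x)\in Z_k:m(f)>0\}\times\BB_R$. In the cases considered, $0<L_l(f)<\infty$ a.e.\ on $W$. Put $u_l=(Q_l^+(f)/L_l(f))^{1/2}$. Where $L_l(f_j)>0$,
\[
\sqrt{f_j}=\Big(\frac{Q_l^+(f_j)}{L_l(f_j)}\Big)^{1/2}-\frac{\sqrt{Q_l^+(f_j)}-\sqrt{f_jL_l(f_j)}}{\sqrt{L_l(f_j)}}.
\]
By \eqref{eq:meas}, the first term tends to $u_l$ in measure on $W$. We estimate the second with \eqref{eq:sqrt} and Chebyshev's inequality. For all $\eta,\lambda>0$, we obtain
\begin{equation}\label{eq:cauchy}
\limsup_j\big|W\cap\{|\sqrt{f_j}-u_l|>\eta\}\big|\le\big|W\cap\{L_l(f)<2\lambda\}\big|+\frac4{\eta^2\lambda}\limsup_j\int_{Z_k}D_{n_j}(f_j).
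\end{equation}
In case (b) the last term vanishes, and we take $l=1$ and let $\lambda\to0$. Under (NC) we have $L_l(f)=(\int_{1/l}^{\pi/2}\omega)\,|\cdot|^\gamma*f\to\infty$ on $W$ as $l\to\infty$. The right-hand side of \eqref{eq:cauchy} is then made arbitrarily small by taking first $\lambda$ and then $l$ large. In both cases $\{\sqrt{f_j}\}$ is Cauchy in measure on $W$, and \eqref{eq:strong} follows.

\emph{Step 4: passage to the limit.} We may assume that $f_j\to f$ a.e. Since $B_{n_j}\to B$ a.e., Fatou's lemma gives
\begin{equation}\label{eq:fatou}
\int_{Z_k}N(f)\le\liminf_j\int_{Z_k}N(f_j),\qquad\int_{Z_k}D(f)\le\liminf_j\int_{Z_k}D_{n_j}(f_j).
\end{equation}
This is condition (i) of Definition \ref{def:sol}. In case (a), $N(f_0)\in L^1_\loc$ by Fatou's lemma, and $f_{0,j}\to f_0$ in $L^1(\BB_k\times\RR^d)$ by (V). In case (b) we use only test functions vanishing near $t=0$. Condition (ii) and the left-hand side of (iii) then pass to the limit, by \eqref{eq:strong}.

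Under (C), the functions $\beta'(f_j)Q(f_j)$ converge to $\beta'(f)Q(f)$ locally in measure and are locally equi-integrable. So (iii) holds.

Under (NC), each $f_j$ satisfies the inequality in (iii) with $I_{n_j}+J_{n_j}$ on the right. Fatou's lemma applies to $J_{n_j}$. In the first term of $I_{n_j}$, the factor $f_j\beta'(f_j)-\beta(f_j)$ is bounded and converges a.e., while $|\cdot|^\gamma*f_j\to|\cdot|^\gamma*f$ in $L^1(Z_k\times\BB_R)$ by \eqref{eq:strong}. In the second term, \eqref{eq:Theta} and \eqref{eq:strong} allow us to replace $\Theta_{n_j}$ by $\Theta_\infty$ and $f_{j*}$ by $f_*$, with vanishing error. Dominated convergence then applies to $\beta(f_j)$. So (iii) holds again, and (a) is proved.

\emph{Step 5: conclusion in case (b).} By \eqref{eq:fatou} and (K1), $f(t,x,\cdot)\in\mM$ for a.e.\ $(t,x)$. The right-hand side of (iii) therefore vanishes. Under (NC), this is seen by letting $n\to\infty$ in \eqref{eq:split} for a Maxwellian, with monotone convergence for $J_n$. Letting $\beta$ increase to the identity, we find that $\mT f$ is a nonnegative measure on $\{t>0\}$. Test it with $\chi(t,x)\psi(v/R)$, where $\chi,\psi\ge0$ are test functions and $\psi=1$ near the origin. As $R\to\infty$, the result tends to $-\iiint f\mT\chi$, which is zero by (ii). Hence $\mT f=0$.
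\end{proof}

\section{Convergence of homogeneous statistical solutions}\label{sec:stat}

In this section and the next, the kernel satisfies (C) or (NC), and $\mu$ is a homogeneous Borel probability measure on $X$ such that
\begin{equation}\label{eq:mu}
\overline N_0=\int_X\int_{[0,1]^d}N(f_0(x,\cdot))\rd x\rd\mu(f_0)<\infty .
\end{equation}

\begin{definition}\label{def:stat}
A Borel probability measure $\rho$ on $\mX$ is a \textbf{homogeneous statistical solution} of \eqref{eq:B} with initial law $\mu$ if
\begin{enumerate}[label=(\roman*)]
\item $\rho$ is homogeneous, and its marginal on $X$ is $\mu$;
\item $\rho$ is carried by a Borel subset of $\mU$;
\item for almost every $t>0$,
\[
\overline m(t)=\overline m_0,\qquad\overline p(t)=\overline p_0,\qquad\overline e(t)\le\overline e_0,\qquad\overline H(t)+\int_0^t\overline D(t')\rd t'\le\overline H_0 .
\]
\end{enumerate}
\end{definition}

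By \eqref{eq:NH}, every such measure satisfies
\begin{equation}\label{eq:mean}
\overline N(t)+\int_0^t\overline D(t')\rd t'\le\overline m_0+2\overline e_0+\overline H_0+\pi^{d/2}\quad\text{for a.e. }t.
\end{equation}

We now define the approximations. Let $\Pi_n=[-n,n)^d$. The set of functions $F\ge0$ on $\Pi_n\times\RR^d$ with $\int_{\Pi_n}N(F)<\infty$ is separable for the distance
\[
\int_{\Pi_n}\!\int\jb v^2|F-G|\rd v\rd x+\Big|\int_{\Pi_n}\big(H(F)-H(G)\big)\rd x\Big| .
\]
Fix a dense sequence in it. Extend each of its terms periodically, and choose for each a solution with kernel $B_n$, as given by Theorem \ref{thm:DL}.

Let $F_0$ be a random datum of law $\mu$. Let $G_{0,n}$ be the first term of the sequence whose distance to the restriction of $F_0$ is less than $1/n$, and let $G_n$ be the chosen solution. These random functions take countably many values, so no measurable selection of solutions is needed. Finally, let $U_n$ be uniformly distributed in $\Pi_n$ and independent of $F_0$. Define
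\begin{equation}\label{eq:rhon}
\rho_n=\text{the law of }(\tau_{U_n}G_{0,n},\tau_{U_n}G_n)\text{ on }\mX.
\end{equation}

\begin{theorem}\label{thm:main}
Assume (C) or (NC), and let $\mu$ be a homogeneous Borel probability measure on $X$ satisfying \eqref{eq:mu}. Then the sequence \eqref{eq:rhon} is tight, and each of its weak limit points is a homogeneous statistical solution of \eqref{eq:B} with initial law $\mu$. In particular, $\mu$-almost every datum has a global renormalized solution.
\end{theorem}

\begin{proof}
The measure $\rho_n$ is homogeneous, being the law of a periodic pair shifted uniformly over a period. It is carried by a countable union of compact orbits of solutions for $B_n$. Its mean densities are the expectations of the averages over $\Pi_n$. By Theorem \ref{thm:DL}, it satisfies condition (iii) of Definition \ref{def:stat}, with $D_n$ in place of $D$ and with its own initial means. By the choice of $G_{0,n}$ and the homogeneity of $\mu$, the initial means of $m$, $p$, $e$ and $H$ differ from those of $\mu$ by at most $1/n$. Hence \eqref{eq:NH} and \eqref{eq:mean} give a constant $C_0$, independent of $n$, such that under $\rho_n$
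\begin{equation}\label{eq:unif}
\overline N_0\le C_0,\qquad\overline N(t)+\int_0^t\overline{D_n}(t')\rd t'\le C_0 .
\end{equation}

Next, $\tau_{U_n}F_0$ has law $\mu$. For $n>R$, the inclusion $U_n+\BB_R\subset\Pi_n$ holds with probability at least $(1-R/n)^d$. On that event,
\[
\|\tau_{U_n}G_{0,n}-\tau_{U_n}F_0\|_{L^1(\BB_R\times\RR^d)}\le1/n .
\]
So the marginals of $\rho_n$ on $X$ converge weakly to $\mu$. In particular, given $\varepsilon>0$, there is a compact set $K\subset X$ to which all of them give mass at least $1-\varepsilon/2$.

Put $\Lambda_k=2^{k+1}\varepsilon^{-1}C_0(k+2)|\BB_k|$. Let $\mA_n$ be the set of pairs $(f_0,f)$ in the above carrier of $\rho_n$ such that $f_0\in K$ and
\[
\int_{\BB_k}N(f_0)+\int_{Z_k}(N+D_n)(f)\le\Lambda_k\quad\text{for all }k\ge1.
\]
The left-hand side is lower semicontinuous on $\mX$, so $\mA_n$ is a Borel set. By homogeneity, \eqref{eq:unif} and Markov's inequality, $\rho_n(\mA_n)\ge1-\varepsilon$. By Theorem \ref{thm:compact}(a), every sequence $w_j\in\mA_{n_j}$ with $n_j\to\infty$ has a subsequence converging to a point of $\mU$.

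Lemma \ref{lem:carrier} now shows that $\{\rho_n\}$ is tight, and that any limit point $\rho$ is carried by a $\sigma$-compact subset of $\mU$. The measure $\rho$ is homogeneous and has marginal $\mu$, because translations and projections are continuous. The projection of its carrier on $X$ is a $\sigma$-compact set of full $\mu$-measure, which proves the last assertion.

It remains to check condition (iii). By Skorokhod's theorem, along the convergent subsequence we can realize the second marginals of $\rho_n$ and $\rho$ by random functions $f_n$ and $f$ on one probability space $\Omega$, with $f_n\to f$ in $Y$ almost surely. Apply (V) on $S=\Omega\times(0,T)\times[0,1]^d$, using \eqref{eq:unif}. We get $\jb vf_n\to\jb vf$ in $L^1(S\times\RR^d)$, and also a.e.\ along a subsequence. This gives the identities for $\overline m$ and $\overline p$.

For the two inequalities, integrate those of $\rho_n$ over an arbitrary measurable subset of $(0,T)$. Apply Fatou's lemma to $|v|^2f_n$, to the integrand of $D_n(f_n)$, and to
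\[
f_n\log f_n+|v|f_n+e^{-|v|}\ge0,
\]
recalling that $|v|f_n$ converges in $L^1$. This gives the inequalities for $\rho$ integrated over the same set, and hence for almost every $t$.
\end{proof}

\begin{remark}
The theorem does not assert that $f$ is a translation-equivariant function of $f_0$. Velocity averaging gives compactness in $(t,x)$ but none in the random parameter, which is why the limit is taken at the level of laws.
\end{remark}

\section{Applications}\label{sec:app}

\subsection{Quasi-periodic, almost periodic and random data}

\begin{cor}\label{cor:qp}
Assume (C) or (NC).
\begin{enumerate}[label=(\roman*)]
\item Let $F\ge0$ be measurable on $\mathbb T^q\times\RR^d$, with $\int_{\mathbb T^q}N(F(y,\cdot))\rd y<\infty$, and let $\ell:\RR^d\to\RR^q$ be any linear map. Then, for almost every $y\in\mathbb T^q$, the datum $F(y+\ell x,v)$ has a global renormalized solution.
\item Let $f_0\ge0$ be a Bohr almost periodic function of $x$ with values in $L^1(\RR^d)$, with $\sup_xN(f_0(x,\cdot))<\infty$. Then Haar-almost every element of its hull has a global renormalized solution.
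\end{enumerate}
\end{cor}

\begin{proof}
In both cases the image of the Haar measure in $X$ is homogeneous. It satisfies \eqref{eq:mu}, by Fubini's theorem in (i) and by lower semicontinuity of $N$ in (ii). Apply Theorem \ref{thm:main}.
\end{proof}

\begin{remark}
Theorem \ref{thm:main} also covers data which are almost surely unbounded. One example is a local Maxwellian whose velocity, log-density and log-temperature are jointly stationary, measurable Gaussian fields, with no condition on the decay of correlations. Another is $\sum_ih(x-x_i,v)$, where $h\ge0$ is bounded with compact support and $\{x_i\}$ is a stationary Poisson process.
\end{remark}

\subsection{Relaxation to global Maxwellians}

In the whole space there are many local Maxwellians that solve the free transport equation, such as those in Remark \ref{rmk:focus}. We first show that homogeneity excludes all but the constant ones.

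\begin{lemma}\label{lem:liouville}
Let $g$ be a homogeneous random element of $Y$ with $\overline N(t)\le C_0$ for a.e.\ $t$. Suppose that, almost surely, $\mT g=0$ for $t>0$ and $g(t,x,\cdot)\in\mM$ for a.e.\ $(t,x)$. Then $g$ is almost surely independent of $(t,x)$.
\end{lemma}

\begin{proof}
We have $g(t,x,v)=g_0(x-tv,v)$, where $g_0(x,v)=\int_0^1g(t,x+tv,v)\rd t$ is homogeneous. Write $\|G\|=\EE\int_{[0,1]^d}\int|G|\rd v\rd x$. By \eqref{eq:shear}, $\|g_0\|\le C_0$ and, for fixed $a\in\RR^d$,
\begin{equation}\label{eq:const}
\|\tau_ag(t)-g(t)\|=\|\tau_ag_0-g_0\|\quad\text{for all }t.
\end{equation}
We show that the left-hand side tends to zero as $t\to\infty$.

Let $G_i=g_0\psi_i$. The substitution $v\mapsto v+a/t$ gives
\[
\int(\tau_ag-g)(t,x,v)\,\psi_i(v)\rd v=\int\big(G_i(x-tv,v+a/t)-G_i(x-tv,v)\big)\rd v .
\]
By \eqref{eq:shear}, the mean of the absolute value of this quantity is at most $\|G_i(\cdot,\cdot+a/t)-G_i\|$. That norm tends to zero, by continuity of translations in $L^1$. Hence $\delta(\tau_ag(t),g(t))\to0$ in $L^1(\Omega\times[0,1]^d)$, where $\Omega$ is the underlying probability space.

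The set $\mM\cap\{N\le\Lambda\}$ is strongly compact in $L^1(\RR^d)$. Indeed, along a subsequence either the masses tend to zero, or they are bounded below. In the second case the energy bounds the mean velocities and the temperatures from above, and the entropy bounds the temperatures from below. On this compact set, $\delta$ and the $L^1$ distance are therefore uniformly equivalent.

Let $t\to\infty$ outside a null set. Both $g(t,x,\cdot)$ and $g(t,x+a,\cdot)$ lie in $\mM\cap\{N\le\Lambda\}$, except on a subset of $\Omega\times[0,1]^d$ of measure at most $2C_0/\Lambda$. It follows that $\int|\tau_ag(t)-g(t)|\rd v\to0$ in measure, and then in $L^1$, by the equi-integrability in (V). By \eqref{eq:const}, $\tau_ag_0=g_0$ almost surely. Taking all $a\in\mathbb Q^d$ completes the proof.
\end{proof}

\begin{theorem}\label{thm:relax}
Assume (NC), or (C) and (P). Let $\rho$ be any homogeneous statistical solution. Then every sequence $t_j\to\infty$ has a subsequence along which the law of $f(t_j+\cdot)$ converges weakly on $Y$ to the law of a random Maxwellian $M=M(v)$, independent of $(t,x)$, with
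\[
\EE\,m(M)=\overline m_0,\qquad\EE\,p(M)=\overline p_0,\qquad\EE\,e(M)\le\overline e_0 .
\]
Moreover, for every $R>0$,
\begin{equation}\label{eq:relax}
\lim_{t\to\infty}\ \EE\inf_{M\in\mM}\int_t^{t+R}\!\!\int_{\BB_R}\int|f(t',x,v)-M(v)|\rd v\rd x\rd t'=0 .
\end{equation}
\end{theorem}

\begin{proof}
Let $C_0$ be the right-hand side of \eqref{eq:mean}. Put $f_j=f(t_j+\cdot)$ and $\eta_j=\int_{t_j}^\infty\overline D$, so that $\eta_j\to0$. By inner regularity of $\rho$, the law of $f_j$ is carried by a $\sigma$-compact set of time translates of solutions. Given $\varepsilon>0$, Markov's inequality provides numbers $\Lambda_k$, independent of $j$, such that with probability at least $1-\varepsilon$
\[
\int_{Z_k}N(f_j)\le\Lambda_k\quad\text{and}\quad\int_{Z_k}D(f_j)\le\Lambda_k\eta_j\quad\text{for all }k.
\]
Theorem \ref{thm:compact}(b) and Lemma \ref{lem:carrier} show that a subsequence of $f_j$ converges in law to a homogeneous $g$ which almost surely satisfies $\mT g=0$ and takes values in $\mM$.

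As in the proof of Theorem \ref{thm:main}, Skorokhod's theorem and (V) give versions such that $\jb vf_j\to\jb vg$ in $L^1(\Omega\times Z_k\times\RR^d)$ for all $k$. Hence $g$ has mean mass $\overline m_0$ and mean momentum $\overline p_0$. By Fatou's lemma, it satisfies $\overline e\le\overline e_0$ and $\overline N\le C_0$. Lemma \ref{lem:liouville} gives $g=M(v)$. The same $L^1$ convergence proves \eqref{eq:relax} along the subsequence. Since the sequence $t_j$ was arbitrary, \eqref{eq:relax} follows.
\end{proof}

\subsection{Weak--strong uniqueness}

For hard spheres, data bounded by a fixed Maxwellian have a local solution bounded by a Maxwellian. It is obtained by an iteration that commutes with translations; see \cite{CIP}. We show that every homogeneous statistical solution continues it. The $L^1$ comparison below is of the type used for finite mass in \cite{LionsFIO,Lu}, with the mean energy inequality taking the place of the global one.

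\begin{theorem}\label{thm:ws}
Assume (C), and let $\rho$ be a homogeneous statistical solution with initial law $\mu$. Suppose that there are $T,K,\alpha>0$ and a measurable map $f_0\mapsto g$, commuting with translations, with the following property. For $\mu$-almost every $f_0$, the function $g$ solves \eqref{eq:B} along characteristics on $(0,T)$ with datum $f_0$, and $0\le g\le Ke^{-\alpha|v|^2}$. Then $f=g$ on $(0,T)$, $\rho$-almost surely.
\end{theorem}

\begin{proof}
The pair $(f,g)$ is homogeneous. Summing the bound in (C) over unit balls gives
\begin{equation}\label{eq:gauss}
\int A(v-w)\jb v^2e^{-\alpha|v|^2}\rd v\le C\jb w^2 .
\end{equation}
Thus $Q^+(g)+gL(g)\le C\jb v^2e^{-\alpha|v|^2}$, and by \eqref{eq:shear} the mean mass and energy of $g$ are constant. Let
\[
y(t)=\EE\int_{[0,1]^d}\int\jb v^2(g-f)_+\rd v\rd x,
\]
which is a bounded function. Since $|f-g|=f-g+2(g-f)_+$, Definition \ref{def:stat}(iii) yields
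\begin{equation}\label{eq:half}
\EE\int_{[0,1]^d}\int\jb v^2|f-g|\rd v\rd x\le2y(t)\quad\text{for a.e. }t\in(0,T).
\end{equation}

As in Step 2 of the proof of Theorem \ref{thm:compact}, $f$ is absolutely continuous along almost every characteristic, with $\mT f=Q(f)$ there. Set $\phi=\jb v^2\mathbf 1_{\{g>f\}}$. Integrating along characteristics and using \eqref{eq:shear}, we obtain
\[
y(t)=\int_0^t\EE\int_{[0,1]^d}\int\phi\,\big(Q(g)-Q(f)\big)\rd v\rd x\rd t' .
\]
All terms here are integrable. For $\phi fL(f)\le\jb v^2gL(f)$ this follows from \eqref{eq:gauss}. For the nonnegative term $\phi Q^+(f)$ it then follows from the identity itself, by Tonelli's theorem.

Since $\phi'+\phi_*'\le\jb v^2+\jb{v_*}^2$, symmetrization gives
\begin{align*}
\int\phi\,\big(Q^+(g)-Q^+(f)\big)\rd v&\le\iint A\,\jb v^2(gg_*-ff_*)_+\rd v\rd v_*\\
&\le\iint A\,\jb v^2\big((g-f)_+\,g_*+g\,(g_*-f_*)_+\big)\rd v\rd v_* .
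\end{align*}
For the loss terms, write $gg_*-ff_*=(g-f)g_*+f(g_*-f_*)$ and use that $f<g$ where $\phi\neq0$:
\[
-\int\phi\,\big(gL(g)-fL(f)\big)\rd v\le\iint A\,\jb v^2\big(-(g-f)_+\,g_*+g\,(f_*-g_*)_+\big)\rd v\rd v_* .
\]
The sum of the two bounds is $\iint A\jb v^2g\,|f_*-g_*|$, which is at most $C\int\jb v^2|f-g|\rd v$ by \eqref{eq:gauss}. Together with \eqref{eq:half}, this gives $y(t)\le2C\int_0^ty$. Hence $y=0$, and \eqref{eq:half} shows that $f=g$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ADVW} R. Alexandre, L. Desvillettes, C. Villani and B. Wennberg, Entropy dissipation and long-range interactions, \emph{Arch. Ration. Mech. Anal.} 152 (2000).

\bibitem{AMUXY} R. Alexandre, Y. Morimoto, S. Ukai, C.-J. Xu and T. Yang, Bounded solutions of the Boltzmann equation in the whole space, \emph{Kinet. Relat. Models} 4 (2011); arXiv:1010.5590.

\bibitem{AV} R. Alexandre and C. Villani, On the Boltzmann equation for long-range interactions, \emph{Comm. Pure Appl. Math.} 55 (2002).

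\bibitem{Arsenio} D. Ars\'enio, On the global existence of mild solutions to the Boltzmann equation for small data in $L^D$, \emph{Comm. Math. Phys.} 302 (2011).

\bibitem{BGL} C. Bardos, F. Golse and C. D. Levermore, Fluid dynamic limits of kinetic equations II: convergence proofs for the Boltzmann equation, \emph{Comm. Pure Appl. Math.} 46 (1993).

\bibitem{BMR} A. C. Bronzi, C. F. Mondaini and R. M. S. Rosa, On the convergence of trajectory statistical solutions, arXiv preprint (December 2024).

\bibitem{CIP} C. Cercignani, R. Illner and M. Pulvirenti, \emph{The Mathematical Theory of Dilute Gases}, Springer, 1994.

\bibitem{Desv} L. Desvillettes, Convergence to equilibrium in large time for Boltzmann and B.G.K. equations, \emph{Arch. Rational Mech. Anal.} 110 (1990).

\bibitem{DL89} R. J. DiPerna and P.-L. Lions, On the Cauchy problem for Boltzmann equations: global existence and weak stability, \emph{Ann. of Math.} 130 (1989).

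\bibitem{DL91} R. J. DiPerna and P.-L. Lions, Global solutions of Boltzmann's equation and the entropy inequality, \emph{Arch. Rational Mech. Anal.} 114 (1991).

\bibitem{Due} M. Duerinckx, On nonlinear Schr\"odinger equations with random initial data, \emph{Math. Eng.} 4 (2022).

\bibitem{Gerard} P. G\'erard, Microlocal defect measures, \emph{Comm. Partial Differential Equations} 16 (1991).

\bibitem{GLPS} F. Golse, P.-L. Lions, B. Perthame and R. Sentis, Regularity of the moments of the solution of a transport equation, \emph{J. Funct. Anal.} 76 (1988).

\bibitem{HST} C. Henderson, S. Snelson and A. Tarfulea, Local well-posedness of the Boltzmann equation with polynomially decaying initial data, \emph{Kinet. Relat. Models} 13 (2020).

\bibitem{LionsFIO} P.-L. Lions, Compactness in Boltzmann's equation via Fourier integral operators and applications I, II, \emph{J. Math. Kyoto Univ.} 34 (1994).

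\bibitem{LionsInf} P.-L. Lions, Conditions at infinity for Boltzmann's equation, \emph{Comm. Partial Differential Equations} 19 (1994).

\bibitem{Lions98} P.-L. Lions, R\'egularit\'e et compacit\'e pour des noyaux de collision de Boltzmann sans troncature angulaire, \emph{C. R. Acad. Sci. Paris S\'er. I} 326 (1998).

\bibitem{Lu} X. Lu, Conservation of energy, entropy identity, and local stability for the spatially homogeneous Boltzmann equation, \emph{J. Statist. Phys.} 96 (1999).

\bibitem{LN} Y.-L. Luo and J.-X. Nie, Global renormalized solutions for hard potential non-cutoff Boltzmann equation without defect measure, arXiv:2602.12511.

\bibitem{MP} S. Mischler and B. Perthame, Boltzmann equation with infinite energy: renormalized solutions and distributional solutions for small initial data and initial data close to a Maxwellian, \emph{SIAM J. Math. Anal.} 28 (1997).

\bibitem{MV} C. Mouhot and C. Villani, Regularity theory for the spatially homogeneous Boltzmann equation with cut-off, \emph{Arch. Ration. Mech. Anal.} 173 (2004).

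\bibitem{OAI} OpenAI, Nonuniqueness for the periodic hard-sphere Boltzmann equation, preprint (2026), github.com/openai/math.

\bibitem{PSS} S. Punshon-Smith and S. Smith, On the Boltzmann equation with stochastic kinetic transport: global existence of renormalized martingale solutions, \emph{Arch. Ration. Mech. Anal.} 229 (2018); arXiv:1606.07451.

\bibitem{Vil} C. Villani, A review of mathematical topics in collisional kinetic theory, in \emph{Handbook of Mathematical Fluid Dynamics}, Vol. I, North-Holland, 2002.

\bibitem{VF} M. I. Vishik and A. V. Fursikov, \emph{Mathematical Problems of Statistical Hydromechanics}, Kluwer, 1988.

\end{thebibliography}

\end{document}
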